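\documentclass[reprint,aps,pra,twocolumn]{revtex4-2}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\sg}{\operatorname{sg}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{Doubly Exponential Range of Slow Discrete Solitons in Anisotropic Two-Dimensional Waveguide Arrays}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study kicked solitons in a strongly anisotropic two-dimensional Kerr waveguide array. Let $1/h$ be the soliton width along the strong coupling, and let $v$ be the phase step of the kick. We prove that for small $h$ there is an asymptotically sharp critical kick $v_c$, fixed by the energy difference between the Hybrid-$X$ and Site-Centered solitons. Below $v_c$ the soliton is pinned forever. Above it, and for $v\le h^5$, the soliton slides according to a pendulum law. Our main result is that, after a correction of the input of relative size $h^2$, it slides over at least $\exp(ch^2/v)$ waveguides. Near the threshold this range is doubly exponential in $1/h$, that is, in the square root of the anisotropy ratio. The range previously proved for a single chain is polynomial in $1/h$, and the range predicted formally for fast solitons is a single exponential. We also show that the critical anisotropy ratio grows like $\ln^2(1/v)$, and we identify the constant. The proof rests on an adiabatic invariant that counts the quanta of the whole radiation continuum.
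\end{abstract}
\maketitle

\section{Introduction}
A discrete soliton moves through a periodic energy landscape, the Peierls-Nabarro (PN) potential \cite{KC}. Its center is often modeled as a pendulum, which oscillates when the soliton is trapped and rotates when it travels \cite{MS}. The model leaves out radiation, so it does not say how long the rotation lasts.

In two-dimensional (2D) Kerr lattices, stable solitons are usually narrow and strongly pinned. Anisotropy changes this. G\'omez-Garde\~nes, Flor\'ia and Bishop computed breathers that move along the strong coupling \cite{GFB}. Al Khawaja, Vinayagam and Al-Marzoug \cite{AVA} estimated the anisotropic PN potential with trial functions and obtained a mobility phase diagram numerically. They found a critical anisotropy that depends on the kick, and they followed solitons over about $300$ sites. Their work gives no law for the critical anisotropy or for the distance traveled.

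The closest rigorous work concerns solitons of large width $1/h$. Jenkinson and Weinstein proved that their PN barrier is exponentially small \cite{JW}. For a single chain, Bernier and Faou proved that a prepared soliton keeps its shape and speed over a number of sites of order $h^{-3}$, and noted that exponentially long times are expected \cite{BF}. That expectation comes from the formal asymptotics of Oxtoby and Barashenkov \cite{OB}, which assume a kick of order one and exclude kicks of order $h^2$. General slow manifold theory also stops at polynomial times here. For a ratio $\mu$ of time scales, Gelfreich and Lerman treat one fast oscillator \cite{GL}. Kristiansen and Wulff allow infinitely many, and obtain stability for times of order $\mu^{-2}$ \cite{KW}.

Here we turn the mobility diagram of Ref.~\cite{AVA} into a theorem for strong anisotropy and small kicks. We show that a prepared slow soliton travels farther than any exponential of $1/h$. A slow soliton meets the waveguides at a frequency $\mu$ far below all radiation frequencies. It can shift radiation quanta between modes, which is why an energy estimate fails after a time $\mu^{-2}$. It can hardly create new quanta, however, and on a lattice each quantum has bounded energy. Counting quanta therefore gives control for times $e^{c/\mu}$. Near the depinning threshold, $\mu$ is itself exponentially small.

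Several tools are borrowed. The separation of the energy into an invariant part and an aliasing part is from Ref.~\cite{BF}. The slow manifold is built by the iteration of Neishtadt, Fraser and MacKay, as presented in Ref.~\cite{KW}. Our invariant refines the classical action of linear oscillators \cite{LM} by the superadiabatic iteration of quantum theory \cite{JP,Nen}. We also use Fourier rearrangement, as in Ref.~\cite{LS}.

Section~\ref{model} states the result. Section~\ref{pn} derives the PN potential, and Sec.~\ref{pin} proves pinning. The long-range estimate is proved in Sec.~\ref{mob}. Section~\ref{diagram} gives the phase diagram in the original variables, and Sec.~\ref{conc} concludes.

\section{Model Equation and Main Result}\label{model}
The array is described by
\begin{equation}
i\partial_t\Psi+d_x\Delta_x\Psi+d_y\Delta_y\Psi+\gamma|\Psi|^2\Psi=0,
\label{dnls}
\end{equation}
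where $\Delta_x$ and $\Delta_y$ are the second differences in the indices $(n,m)\in\mathbb Z^2$. We take $d_x,\gamma>0$ and $d_y\ge0$. For power $P=\sum|\Psi_{n,m}|^2$, put
\begin{equation}
h=\frac{\gamma P}{4d_x},\qquad \beta=\frac{16d_xd_y}{\gamma^2P^2},\qquad \frac{d_y}{d_x}=\beta h^2,
\label{scal}
\end{equation}
and $\Psi_{n,m}(t)=h\sqrt{2d_x/\gamma}\,u_m(nh,\tau)$ with $\tau=d_xh^2t$. We fix $\beta$ and let $h$ be small. The case $\beta=0$ is the single chain.

We identify each row with its band-limited interpolant
\[
u_m(x)=\int_{-\pi/h}^{\pi/h}\hat u_m(\xi)e^{ix\xi}d\xi,
\]
and call the space of such fields $\cB$. Let $\langle u,f\rangle=\re\sum_m\int u_m\bar f_m\,dx$ and $\|u\|_1^2=\|u\|^2+\|\partial_xu\|^2$, with dual norm $\|\cdot\|_{-1}$. Equation~\eqref{dnls} becomes $i\dot u=\nabla H(u)$ with $\|u\|^2=2$. By Poisson summation \cite{BF}, $H=H_0+H_1$, where
\begin{align}
H_0&=\tfrac12\langle Ku,u\rangle-\tfrac12\sum_m\int|u_m|^4dx,\\
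H_1&=-\sum_m\int\cos(2\pi x/h)\,|u_m|^4dx.
\end{align}
Here $K=\sigma(\xi)-\beta\Delta_y$ and $\sigma=4h^{-2}\sin^2(h\xi/2)$. On the band, $4\xi^2/\pi^2\le\sigma\le\xi^2$. The part $H_0$ is invariant under all translations in $x$.

As $h\to0$ the stationary problem becomes the continuous-discrete equation \cite{Ace}
\begin{equation}
(K_0+\omega_0)Q=2Q^3,\qquad\|Q\|^2=2,
\label{lim}
\end{equation}
with $K_0=-\partial_x^2-\beta\Delta_y$. A real solution, even in $x$, is called nondegenerate if for some $c>0$ and all real $f$
\begin{equation}
\begin{aligned}
\langle(K_0+\omega_0-6Q^2)f,f\rangle&\ge c\|f\|_1^2,&&f\perp Q,Q',\\
\langle(K_0+\omega_0-2Q^2)f,f\rangle&\ge c\|f\|_1^2,&&f\perp Q.
\end{aligned}
\label{nd}
\end{equation}
Testing with broad, distant functions shows that $\omega_0>0$. At $\beta=0$ the solution $Q_m=\delta_{m0}\operatorname{sech}x$, $\omega_0=1$, is nondegenerate \cite{Wei}. By the implicit function theorem it continues as a nondegenerate solution over a maximal interval $0\le\beta<\beta_*$, with $\beta_*>0$. We treat this whole branch.

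The decay rate of the spectrum of $Q$ is
\begin{equation}
a(\beta)=\sup\Big\{b:\int e^{b|\xi|}\sup_m|\hat Q_m(\xi)|\,d\xi<\infty\Big\}.
\label{adef}
\end{equation}
In particular $a(0)=\pi/2$. We shall see that $0<a<\infty$.

In Sec.~\ref{pn} we construct a profile $\phi$ close to $Q$, and we assign a phase $\theta$ and a center $X$ to the fields near its orbit. We also construct the Site-Centered soliton $u^{\rm SC}$ at $X=0$, the Hybrid-$X$ soliton $u^{\rm HX}$ at $X=h/2$, and the PN potential $V$. They satisfy
\begin{equation}
\begin{aligned}
V(X)&=B\,[\sin^2(\pi X/h)+o(1)],\\
B&=H(u^{\rm HX})-H(u^{\rm SC})=e^{-(2\pi a+o(1))/h}.
\end{aligned}
\label{barrier}
\end{equation}

The kicked soliton $u^k$ has lattice values $e^{iknh}u^{\rm SC}_m(nh)$, so the phase step per waveguide is $v=kh$. We say that a solution \emph{slides} as long as
\begin{equation}
\begin{gathered}
\|u-e^{i\theta}\phi(\cdot-X)\|_1\le Ck,\\
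\big|\dot X-2\sqrt{k^2-V(X)}\big|\le Ch^2k.
\end{gathered}
\label{slide}
\end{equation}

\begin{theorem}\label{main}
Fix $\beta\in[0,\beta_*)$ and $\delta\in(0,1)$, and put $k_c=\sqrt B$. There are $c,C>0$ such that the following holds for all small $h$.

(a) If $0\le k\le(1-\delta)k_c$, the solution starting at $u^k$ stays within $Ck_c$ of $e^{i\theta}\phi(\cdot-X)$, with $|X|<h/2$, for all time.

(b) If $(1+\delta)k_c\le k\le h^4$, the solution starting at $u^k$ slides over at least $h^{-2}$ waveguides.

(c) For $k$ as in (b), there is an input $\tilde u^k$ of the same power, with $\|\tilde u^k-u^k\|_1\le Ch^2k$, that slides over at least
\begin{equation}
\exp(ch/2k)
\end{equation}
waveguides. More generally, let $e^{-ch/k}\le\eta\le h^4$. Every solution of the same power with $\|u(0)-\tilde u^k\|_1\le\eta k$ slides for $0\le\tau\le ch^3/\eta$.
\end{theorem}

For $k=2k_c$, the range in (c) is $\exp\exp[(\pi a+o(1))/h]$. In the proofs, constants may depend on $\beta$ and $\delta$, but not on $h$ or $k$.

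\section{Collective Coordinates and the PN Potential}\label{pn}

\subsection{The soliton profile}
Call a field \emph{bell-shaped} if each $\hat u_m$ is nonnegative, even and nonincreasing in $|\xi|$.

\begin{lemma}\label{prof}
For small $h$, $H_0$ has a real, even critical point $\phi$ on the sphere $\|u\|^2=2$ of $\cB$. Its Lagrange multiplier $\omega$ tends to $\omega_0$, and $\|\phi-Q\|_1\to0$. The operators
\[
L_+=K+\omega-6\phi^2,\qquad L_-=K+\omega-2\phi^2
\]
satisfy \eqref{nd} on $\cB$, with $\phi$ in place of $Q$, uniformly in $h$. Both $Q$ and $\phi$ are bell-shaped.
\end{lemma}

\begin{proof}
Let $Q_h$ be the normalized truncation of $Q$ to the band. Suppose the first bound in \eqref{nd} is not uniform for $K$ and $Q_h$. Then there are $f_h\perp Q_h,Q_h'$ with
\[
\langle(K+\omega_0)f_h,f_h\rangle=1,\qquad 6\|Q_hf_h\|^2\ge1-o(1).
\]
The potential term is compact in $H^1$. A weak limit $f\perp Q,Q'$ therefore satisfies $6\|Qf\|^2\ge1\ge\langle(K_0+\omega_0)f,f\rangle$, contradicting \eqref{nd}. The second bound is proved in the same way.

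So $H_0$ is uniformly convex in a chart of fixed size around $Q_h$ on the real, even part of the sphere. Its constrained gradient at $Q_h$ tends to zero. Let $\phi$ be its unique minimizer in this chart. By symmetry, $\phi$ is critical on the whole sphere. On the band it solves
\begin{equation}
\hat\phi=2\cR\rho,\quad \rho_m=\hat\phi_m^{*3},\quad \cR=(\sigma+\omega-\beta\Delta_y)^{-1},
\label{four}
\end{equation}
where $*$ denotes convolution. This equation bounds every Sobolev norm of $\phi$ uniformly. The coercivity bounds pass from $Q_h$ to $\phi$.

Suppose that $Q$ is bell-shaped. Form $\phi^\sharp\in\cB$ by replacing each $\hat\phi_m$ with the symmetric decreasing rearrangement of its modulus. Rearrangement preserves $L^2$ norms and contracts $L^2$ distances \cite{LL}, and $\sigma$ increases with $|\xi|$ on the band. Hence $\langle K\phi^\sharp,\phi^\sharp\rangle\le\langle K\phi,\phi\rangle$. By the Riesz inequality \cite{LL}, the quartic integral does not decrease. Thus $H_0(\phi^\sharp)\le H_0(\phi)$.

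The difference $f=\phi^\sharp-\phi$ satisfies $\|f\|\le2\|\phi-Q\|$ and $\langle Kf,f\rangle\le-2\langle K\phi,f\rangle$. So $\|f\|_1\to0$, and uniqueness gives $\phi^\sharp=\phi$.

The same argument shows that the set of $\beta$ for which $Q$ is bell-shaped is open in $[0,\beta_*)$. This set is also closed and contains $0$, so it is the whole interval.
\end{proof}

\subsection{Size of the lattice correction}
The PN barrier will be governed by
\[
G=-H_1(\phi)=2\pi\sum_m\hat\phi_m^{*4}(2\pi/h).
\]

\begin{lemma}\label{rate}
We have $0<a<\infty$ and $h\ln G\to-2\pi a$. For each $b<a$, $\|e^{b|\xi|}\rho\|$ stays bounded as $h\to0$.
\end{lemma}

\begin{proof}
\emph{Upper bound.} Put $F=\sup_m\hat\phi_m$ and $F_2=(\sum_m\hat\phi_m^2)^{1/2}$. The matrix $\cR$ has nonnegative entries and row sums $(\sigma+\omega)^{-1}$. Hence
\begin{equation}
F\le\frac{C\,F^{*3}}{1+\xi^2},\qquad F_2\le\frac{C\,F*F*F_2}{1+\xi^2}.
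\label{env}
\end{equation}
The function $I(b)=\int e^{b|\xi|}F$ is continuous in $b\ge0$. For every $R>0$,
\[
I(b)\le\int_{|\xi|\le R}e^{b|\xi|}F+CR^{-2}I(b)^3.
\]
Also $F\to\sup_m\hat Q_m$ in $L^1$, because $\|\phi-Q\|_1\to0$.

Suppose that $I(0)\le M$, that the first term on the right is at most $M$, and that $CR^{-2}(M+1)^3<1$. Then $I$ cannot take the value $M+1$ on $[0,b]$, so $I(b)<M+1$. Choosing first $M$, then $R$, then a small $b>0$, and using Fatou's lemma, we get $a>0$. For any $b\in(0,a)$, choose $M$ larger than the integral in \eqref{adef}, then $R$, then $h$ small. This bounds $I(b)$.

The second inequality in \eqref{env} now gives
\[
\|e^{b|\xi|}F_2\|\le Ce^{bR}+CR^{-2}I(b)^2\|e^{b|\xi|}F_2\|.
\]
For large $R$ this bounds the left side. Young's inequality then bounds $\|e^{b|\xi|}\rho\|$ and gives $G\le C_be^{-2\pi b/h}$.

\emph{Lower bound.} Equation~\eqref{four} implies $\hat\phi_m\ge c(1+\xi^2)^{-1}\hat\phi_m^{*3}$ on the band. In particular, a nonzero row is positive throughout the band. Put $\psi(s)=-\ln\hat\phi_m(s+1)$ for $s\ge0$. Take $\xi=s_1+s_2+s_3+1$, and restrict the first two convolution variables to $[s_j,s_j+\frac12]$. Monotonicity gives
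\begin{equation}
\psi\Big(\sum_{j=1}^3s_j\Big)\le\sum_{j=1}^3\psi(s_j)+C\ln\Big(2+\sum_{j=1}^3s_j\Big),
\label{sub}
\end{equation}
with $C$ independent of $m$. Iterating, we obtain for $s\ge1$ and arguments within the band
\begin{equation}
\frac{\psi(3^js)}{3^js}\le\frac{\psi(s)}s+C'\frac{\ln(2+s)}s.
\label{trip}
\end{equation}
These inequalities hold for $Q$ without a band restriction, so $a<\infty$.

Let $\epsilon>0$. By \eqref{adef}, there are arbitrarily large $s$, and corresponding rows $m$, with $\hat Q_m(s+1)>e^{-(a+\epsilon)s}$. Fix such a pair for which the last term of \eqref{trip} is below $\epsilon$. The functions $\hat\phi_m$ are monotone on $\xi>0$ and converge in $L^2$ to the continuous function $\hat Q_m$, so they converge pointwise there. For small $h$ it follows that $\psi(0)$ is bounded and $\psi(3^js)\le(a+2\epsilon)3^js$.

Write $l=\lceil\pi/(2hs)\rceil$ in base three, and apply \eqref{sub} with $s_3=0$ a total of $O(\ln l)$ times. This gives
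\[
\psi(ls)\le(a+2\epsilon)ls+O(\ln^2h).
\]
Finally, monotonicity gives $G\ge c\,\hat\phi_m(\frac\pi{2h}+1)^4\ge ce^{-4\psi(ls)}$. Since $\epsilon$ is arbitrary, the lower bound follows.
\end{proof}

\subsection{Exact reduction and the potential}
We use canonical collective coordinates in the manner of Ref.~\cite{Tom}. Let $\chi=-\phi'/\|\phi'\|^2$, and let $W$ be the complex orthogonal complement of $\phi$ and $\chi$ in $\cB$. Write
\begin{equation}
u=e^{i\theta}f(\cdot-X),\qquad f=\alpha_1\phi+i\alpha_2\chi+w,
\end{equation}
with $w\in W$. The real numbers $\alpha_1,\alpha_2$ are fixed by
\[
\|f\|^2=2,\qquad \Pi(f):=\tfrac12\langle-if',f\rangle=p.
\]
By the implicit function theorem they are analytic in $(p,w)$ on a ball $|p|+\|w\|_1<r_0$, with $r_0$ independent of $h$. To first order, $f=\phi+ip\chi+w$. The same theorem determines $\theta$ and $X$ from $\langle f,i\phi\rangle=\langle f,\chi\rangle=0$. Analyticity always refers to the complexification of $W$ regarded as a real space.

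Since $\phi\perp\chi$, we have the identity
\[
\tfrac12\langle i\dot u,u\rangle=-\dot\theta+p\dot X+\tfrac12\langle i\dot w,w\rangle.
\]
With $\cH(X,p,w)=H(u)$ and $J=-i$, the exact equations of motion are therefore
\begin{equation}
\dot X=\cH_p,\qquad\dot p=-\cH_X,\qquad\dot w=J\nabla_w\cH.
\label{can}
\end{equation}

For $f_1,\dots,f_4\in\cB$,
\[
\Big|\sum_m\int e^{\pm2\pi ix/h}f_1f_2f_3f_4\,dx\Big|\le Ch^2\prod_j\|f_j\|_1.
\]
Indeed, at least two factors must have frequency above $\pi/4h$ in modulus. We bound these in $L^2$ by $Ch\|f_j\|_1$, and the other two in $L^\infty$. With $q=2\pi X/h$ and $s=|p|+\|w\|_1$, Taylor expansion gives
\begin{equation}
\begin{aligned}
\cH={}&H_0(\phi)-G\cos q-\langle\ell_q,w\rangle\\
&+\tfrac12\mathcal Q(p,w)+O(h^2s^2+s^3).
\end{aligned}
\label{tay}
\end{equation}
This holds also for complex arguments with $\im q$ bounded. Here $\ell_q$ is the truncation of $4\cos(2\pi x/h+q)\phi^3$ to the band, and
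\begin{align*}
\mathcal Q={}&\langle L_+\re w,\re w\rangle\\
&+\langle L_-(p\chi+\im w),p\chi+\im w\rangle\ge cs^2
\end{align*}
for real arguments.

After decreasing $r_0$, $\cH$ is uniformly convex in $(p,w)$. We define the PN potential by
\[
V(X)=\min_{p,w}\cH(X,p,w)-\min_{p,w}\cH(0,p,w).
\]
Complex conjugation shows that the minimizer has $p=0$ and $\im w=0$. Reflection shows that $V$ is even. By \eqref{can}, critical points of $V$ give stationary solitons. Those at $X=0$ and $X=h/2$ are $u^{\rm SC}$ and $u^{\rm HX}$. Each is real and even about its center.

\begin{lemma}\label{pot}
For $\im q$ bounded, $\|\ell_q\|_{-1}^2\le CG$. As a function of real $q$, $V/G$ converges to $1-\cos q$ in $C^2$. Consequently $0\le V\le V(h/2)=B$, $B/G\to2$, and \eqref{barrier} holds.
\end{lemma}

\begin{proof}
On the band, put $\rho_\pm(\xi)=\rho(2\pi/h\mp\xi)$. Then $\hat\ell_q=2(e^{iq}\rho_++e^{-iq}\rho_-)$. Convolution preserves the bell shape, so $\rho\ge\rho_+\ge0$ on the band. By \eqref{four},
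\[
G=2\pi\int\rho_+\cdot\hat\phi\,d\xi\ge4\pi\int\rho_+\cdot\cR\rho_+\,d\xi.
\]
This proves the first claim.

By the contraction principle, the minimizer is $O(\sqrt G)$ and extends analytically to $|\im q|<1$. Hence $V/G$ is bounded and analytic in this strip. For real $q$, Eq.~\eqref{tay} gives
\[
V=\text{const}-G\cos q+m(q)+o(G),
\]
where $m(q)$ is the minimum of $\frac12\langle L_+w,w\rangle-\langle\ell_q,w\rangle$ over real $w\in W$.

Form $\tilde\ell_q$ by cutting $\rho_\pm$ off to the intervals $\pm[\pi/2h,\pi/h]$. By Lemma~\ref{rate} with $2a/3<b<a$, the discarded part has norm $O(e^{-3\pi b/2h})=o(\sqrt G)$. The function $\tilde w=(K+\omega)^{-1}\tilde\ell_q$ has only high frequencies. Thus $\|\tilde w\|_1\le C\sqrt G$ and $\|\tilde w\|\le Ch\sqrt G$. Its projection onto $W$ therefore solves the Euler equation for $m(q)$ up to $o(\sqrt G)$ in the dual norm. It follows that
\[
m(q)=-\tfrac12\langle\tilde\ell_q,(K+\omega)^{-1}\tilde\ell_q\rangle+o(G).
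\]
The first term does not depend on $q$, since the two intervals are disjoint. So $V/G\to1-\cos q$ on the real axis, and Vitali's theorem gives convergence of the derivatives. As $V$ is even and periodic, its only critical points are $q=0$ and $q=\pi$ modulo $2\pi$.
\end{proof}

Equation~\eqref{tay} and Lemma~\ref{pot} also give the bound
\begin{equation}
p^2+\|w\|_1^2\le C\,[\cH-H(u^{\rm SC})+B].
\label{conf}
\end{equation}
A continuous path of small excess energy that starts in the coordinate domain can therefore never leave it. This applies to all the solutions considered below, for all time.

\section{Pinning Below the Critical Kick}\label{pin}
The kick shifts the periodic lattice spectrum by $k$ and leaves the moduli of the lattice values unchanged. For $k\le h^4$,
\begin{align}
H(u^k)-H(u^{\rm SC})&=\frac{1-\cos kh}{h^2}\langle\cos(h\xi)u^{\rm SC},u^{\rm SC}\rangle\nonumber\\
&=k^2[1+O(h^2)].
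\label{kick}
\end{align}
Since $u^k(-x)=\overline{u^k(x)}$, the path $k\mapsto u^k$ has $\theta=X=0$. By \eqref{conf} it stays in the coordinate domain.

If $k\le(1-\delta)k_c$, energy conservation gives $V(X(\tau))<B$ for all $\tau$. The center can then never reach $\pm h/2$. Together with \eqref{conf}, this proves Theorem~\ref{main}(a).

We need one more property of the kick. Let $\omega'$ be the frequency of $u^{\rm SC}$. The stationary equation gives
\[
\nabla H(u^k)+\omega'u^k=[\sigma(\xi)-\sigma(\xi-k)]u^k.
\]
In particular $u^k$ is bounded in $H^2$. The multiplier on the right is $2k\xi+O(kh^2|\xi|^3+k^2)$. The right side is thus $2k\nabla\Pi(u^k)+O(h^2k)$ in $\|\cdot\|_{-1}$. Variations of $(p,w)$ preserve the power, and $\Pi=p$. Hence, at $u^k$,
\begin{equation}
\cH_p=2k+O(h^2k),\qquad\|\nabla_w\cH\|_{-1}\le Ch^2k.
\label{kick2}
\end{equation}

\section{Long-Range Mobility}\label{mob}

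\subsection{Slow and fast variables}
From now on $(1+\delta)k_c\le k\le h^4$. We replace $(p,w)$ by $(kp,kw)$ and set
\[
z=(q,p),\quad \cK=\frac{\cH-H(u^{\rm SC})}{k^2},\quad\mu=\frac{2\pi k}h\le2\pi h^3.
\]
With $Z=(\cK_p,-\cK_q)$ and $\nabla=\nabla_w$, Eq.~\eqref{can} becomes
\begin{equation}
\dot z=\mu Z(z,w),\qquad\dot w=J\nabla\cK(z,w).
\end{equation}
On every fixed bounded complex set, Eq.~\eqref{tay} reads
\begin{equation}
\cK=\tfrac12\mathcal Q(p,w)-k^{-1}\langle\ell_q,w\rangle+U_0(q)+O(h^2).
\label{Kexp}
\end{equation}
All terms are bounded, because $G\le Ck^2$. By Cauchy's estimates, the derivatives of the remainder are also $O(h^2)$. In particular $\nabla^2\cK=A_0+O(h^2)$, where $A_0$ is constant and coercive.

Write $W_{\pm1}$ for $W$ with the norm $\|\cdot\|_1$ and its dual norm. Since the band is finite,
\begin{equation}
\|w\|_{-1}\le\|w\|_1\le Ch^{-2}\|w\|_{-1}.
\label{bern}
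\end{equation}
We write $\varepsilon=e^{-c/\mu}$ and allow $c$ to decrease finitely many times. Because $\mu\le2\pi h^3$, this absorbs any fixed power of $1/h$.

By \eqref{conf}, solutions with $\cK\le2$ have $|p|+\|w\|_1\le C_0$ for all time. Let $D_s$ be the complex $s$-neighborhood, in the maximum norm, of the real cylinder $q\in\mathbb R/2\pi\mathbb Z$, $|p|\le C_0$. For $z\in D_8$ and $\|f\|_{-1}<1$, the contraction principle gives a bounded analytic solution $w=\Gamma(z,f)\in W_1$ of $\nabla\cK(z,w)=f$. Put $g_0(z)=\Gamma(z,0)$.

\begin{lemma}\label{pend}
Consider a solution with $\cK=1+O(h^2)$ and $p(0)>0$. It slides as long as $\|w-g_0(z)\|_1=O(h^2)$. The input $u^k$ satisfies these conditions at $\tau=0$.
\end{lemma}

\begin{proof}
The linear term in \eqref{Kexp} involves only $\re w$. The minimum over $w$ of the explicit part of \eqref{Kexp} is therefore $\kappa p^2$ plus a function of $q$, for some constant $\kappa$. Setting $p=0$ identifies that function up to $O(h^2)$. When $\|w-g_0\|_1=O(h^2)$, we thus have
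\[
\cK=\kappa p^2+V/k^2+O(h^2),\quad\cK_p=2\kappa p+O(h^2).
\]
By \eqref{kick} and \eqref{kick2}, $u^k$ is such a point, with $V=0$, $\cK=1+O(h^2)$ and $\cK_p=2+O(h^2)$. So its $p$ is $1+O(h^2)$, and $\kappa=1+O(h^2)$.

Along the solution, $p^2=1-V/k^2+O(h^2)$. Since $V/k^2\le(1+\delta)^{-2}$, $p$ stays positive and bounded away from zero. Now $\dot X=k\cK_p$ gives \eqref{slide}.
\end{proof}

It remains to keep $w$ near $g_0(z)$. We use the following iteration twice.

\begin{lemma}\label{iter}
Let $\Phi(z,\zeta,\zeta')$ be analytic, with values in a Banach space, for $z\in D_s$ and $\|\zeta\|,\|\zeta'\|<M$. Suppose that $\|\Phi(z,0,0)\|\le M/4$, and that $\Phi$ has Lipschitz constant $\nu\le1/4$ in each of $\zeta$ and $\zeta'$. Then there is an analytic $\zeta$ on $D_{s-2}$, with values in the range of $\Phi$, such that $\|\zeta\|,\|\partial\zeta\|\le M/2$ and
\begin{gather*}
\|\zeta-\Phi(z,0,0)\|\le\nu M,\\
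\|\zeta-\Phi(z,\zeta,\partial\zeta)\|\le M2^{-1/(4\nu)}.
\end{gather*}
If $\Phi$ preserves reality, $\zeta$ is real for real $z$.
\end{lemma}

\begin{proof}
Let $\zeta_0=0$, $\zeta_{j+1}=\Phi(z,\zeta_j,\partial\zeta_j)$ and $d=4\nu$. Let $e_j$ be the supremum of $\|\zeta_{j+1}-\zeta_j\|$ on $D_{s-1-(j-1)d}$. Cauchy's estimate gives $\|\partial\zeta_1\|\le M/4$ on $D_{s-1}$, so $e_1\le\nu M/2$. It also gives
\[
e_{j+1}\le\nu(1+1/d)e_j\le e_j/2.
\]
Since $\sum e_j\le\nu M$ and $\sum e_j/d\le M/4$, the iterates and their derivatives stay bounded by $M/2$. Take $\zeta=\zeta_j$ with $j=\lfloor1/d\rfloor$.
\end{proof}

First apply the lemma to $\Phi=\Gamma(z,\mu J^{-1}\zeta'Z(z,\zeta))$, for which $\nu=O(\mu)$. We obtain $g:D_6\to W_1$ with $g=g_0+O(\mu)$. By \eqref{bern}, its residual satisfies
\begin{equation}
r:=J\nabla\cK(z,g)-\mu\,\partial g\,Z(z,g)=O(\varepsilon)
\end{equation}
in $W_1$. The radiation field $y=w-g(z)$ obeys
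\begin{equation}
\dot y=r+\Lambda(z)y+O(\|y\|_1^2)\quad\text{in }W_1,
\label{yeq}
\end{equation}
where
\[
\Lambda=JA-\mu\,\partial g\,\partial_wZ(z,g),\qquad A=\nabla^2\cK(z,g).
\]
The remainder in \eqref{yeq} is uniform because $\nabla^3\cK=O(h^2)$ compensates the loss in \eqref{bern}.

\subsection{Counting the radiation quanta}
Let $\cD=\mu Z(z,g(z))\cdot\partial_z$ be the derivative along the slow motion. Operator norms are taken on $W_1$ unless stated otherwise.

\begin{lemma}\label{inv}
There is a quadratic form $N(z,y)$ in $y$ such that, for real $z$,
\begin{equation}
ch^2\|y\|_1^2\le N\le C\|y\|_1^2,
\label{Npos}
\end{equation}
and, along solutions with $\cK\le2$,
\begin{equation}
|\dot N|\le C(\varepsilon\|y\|_1+\|y\|_1^3).
\label{Ndot}
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the sign of the frequency.} Let $\lambda$ be real and $z\in D_6$. On the complexification of $W$, the Hermitian part of $\lambda J+A$ is $A_0+O(h^2)$, which is coercive. By the Lax--Milgram lemma, $(\lambda-JA)^{-1}$ is bounded from $W_{-1}$ to $W_1$, uniformly in $\lambda$. The identity
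\[
\lambda(\lambda-JA)^{-1}=1+(\lambda-JA)^{-1}JA
\]
then gives
\begin{equation}
\|(\lambda-T)^{-1}\|\le\frac C{1+|\lambda|}
\label{res}
\end{equation}
for $T=JA$. The same bound holds for $JA_0$, and for every $T$ within $O(\mu)$ of $JA$.

For such $T$ define
\[
\sg T=\frac1\pi\,{\rm p.v.}\!\int_{\mathbb R}(\lambda-T)^{-1}d\lambda.
\]
This is the holomorphic function of $T$ that equals $i$ in the upper half plane and $-i$ in the lower. It commutes with $T$, its square is $-1$, and it is real when $T$ is real. The resolvent identity and \eqref{res} give
\[
\|\sg T-\sg T'\|\le C\|T-T'\|
\]
for any two such operators. The operator $JA_0$ is skew-adjoint for the inner product $\langle A_0\cdot,\cdot\rangle$, so $\sg(JA_0)$ is uniformly bounded. By \eqref{bern}, $\|JA-JA_0\|\le C$. Hence $\sg(JA)$ is uniformly bounded on $D_6$.

\emph{Step 2: transport of the sign.} Apply Lemma~\ref{iter} to
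\[
\Phi=\sg\big[\Lambda-\tfrac\mu2\,\zeta\,(Z(z,g)\cdot\zeta')\big],
\]
again with $\nu=O(\mu)$. We obtain $S$ on $D_4$ with $S^2=-1$ and $S=\sg(JA)+O(\mu)$. It lies within $O(\varepsilon)$ of an operator that commutes with $\Lambda-\frac12S\cD S$. Differentiating $S^2=-1$ gives $[S\cD S,S]=2\cD S$. Since $\|\Lambda\|\le Ch^{-2}$, we conclude that
\begin{equation}
\cD S=[\Lambda,S]+O(\varepsilon).
\label{Seq}
\end{equation}

\emph{Step 3: transport of the Poisson structure.} The Poisson bracket of the system is
\[
\{Y,Y'\}=\mu(Y_qY'_p-Y_pY'_q)+\langle\nabla Y,J\nabla Y'\rangle.
\]
For fixed $f_1,f_2\in W$ put $Y_j=\langle y,f_j\rangle$. Then $\{Y_1,Y_2\}=\langle f_1,\cJ(z)f_2\rangle$, where
\[
\cJ=J+\mu\big(g_q\langle g_p,\cdot\rangle-g_p\langle g_q,\cdot\rangle\big)=J+O(\mu).
\]
The Jacobi identity states that
\[
\{\{Y_1,Y_2\},\cK\}=\{\{Y_1,\cK\},Y_2\}+\{Y_1,\{Y_2,\cK\}\}.
\]
Insert $\{Y_j,\cK\}=\langle\dot y,f_j\rangle$ from \eqref{yeq} and evaluate at $y=0$. The quadratic remainder does not contribute, and $\partial r=O(\varepsilon)$ by Cauchy's estimate. Hence
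\begin{equation}
\cD\cJ=\Lambda\cJ+\cJ\Lambda^{T}+O(\varepsilon),
\label{Jeq}
\end{equation}
where the transpose refers to $\langle\cdot,\cdot\rangle$.

\emph{Step 4: the invariant.} Put $\mathcal N=\cJ^{-1}S$ and $N=\langle\mathcal Ny,y\rangle$. Equations \eqref{Seq} and \eqref{Jeq} combine to
\[
\cD\mathcal N+\Lambda^T\mathcal N+\mathcal N\Lambda=O(\varepsilon).
\]
Both $\mathcal N$ and $\partial\mathcal N$ are bounded, and $\dot z=\mu Z(z,g)+O(\mu\|y\|_1)$. With \eqref{yeq}, this proves \eqref{Ndot}.

For real $z$, the operator $JA$ is skew-adjoint for $\langle A\cdot,\cdot\rangle$. By \eqref{res} and \eqref{bern}, its modulus satisfies $c\le|JA|\le Ch^{-2}$. Since $\sg(JA)=JA|JA|^{-1}$,
\[
N=\langle A|JA|^{-1}y,y\rangle+O(\mu\|y\|_1^2).
\]
As $\mu=O(h^3)$, this proves \eqref{Npos}.
\end{proof}

The last formula shows that $N/2$ is, to leading order, the sum over all modes of energy divided by frequency. No gap between different radiation frequencies was used.

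\subsection{Distance traveled}
\emph{Proof of Theorem~\ref{main}(c).} Let $(z_0,w_0)$ be the coordinates of $u^k$. Define $\tilde u^k$ by the coordinates $(z_0,g(z_0))$, with $\theta=0$. By \eqref{kick2} and $g=g_0+O(\mu)$, we have $\|w_0-g(z_0)\|_1\le Ch^2$. Hence $\|\tilde u^k-u^k\|_1\le Ch^2k$.

Let $\sqrt\varepsilon\le\eta\le h^4$, and let $u(0)$ be within $\eta k$ of $\tilde u^k$. By \eqref{conf} and the finite band, these fields are bounded in $H^2$, so their unscaled coordinates depend on them in a uniformly Lipschitz way. Thus $\|y(0)\|_1\le C\eta$, $\cK=1+O(h^2)$ and $p(0)>0$. In particular $N(0)\le C_1\eta^2$.

As long as $N\le2C_1\eta^2$, Lemma~\ref{inv} gives
\[
\|y\|_1\le C\eta/h,\qquad|\dot N|\le C\eta^3/h^3.
\]
The bound on $N$ therefore persists for $\tau\le ch^3/\eta$. During this time $\|w-g_0\|_1=O(h^3)$, and the solution slides by Lemma~\ref{pend}.

A sliding solution passes at least $c\mu$ waveguides per unit time. With $\eta=\sqrt\varepsilon$, the total is at least $c\mu h^3\varepsilon^{-1/2}\ge c\mu^2\varepsilon^{-1/2}$. For small $h$ this exceeds $\varepsilon^{-1/4}$, which is the stated range. \qed

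\medskip
\emph{Proof of Theorem~\ref{main}(b).} For the plain kick we know only that $\|y(0)\|_1=O(h^2)$. We use the radiation energy, as in Refs.~\cite{BF,KW}:
\[
\cE=\cK(z,g+y)-\cK(z,g)-\langle\nabla\cK(z,g),y\rangle.
\]
By \eqref{Kexp}, $\cE$ is comparable to $\|y\|_1^2$, and $\partial_z\cE=O(h^2\|y\|_1^2)$ at fixed $y$. The exact equation for $y$ is
\[
\dot y=J\nabla_y\cE+r-\mu\,\partial g\,[Z(z,g+y)-Z(z,g)].
\]
The first term does not change $\cE$.

For $j=q,p$, put $b_j=\langle(\partial_j\nabla\cK)(z,g),y\rangle$. The expression in square brackets equals $(b_p,-b_q)+O(h^2\|y\|_1^2)$. We differentiate $\nabla\cK(z,g(z))=O(\mu)$, using Cauchy's estimate, and find
\[
\langle\nabla_y\cE,\partial_jg\rangle=-b_j+O(h^2\|y\|_1).
\]
The products $b_qb_p$ cancel, which leaves
\[
|\dot\cE|\le C\mu h^2\cE+C\varepsilon.
\]
For any fixed $L$, Gronwall's inequality gives $\|y\|_1\le C_Lh^2$ for $\mu\tau\le Lh^{-2}$. By Lemma~\ref{pend}, the solution slides over at least $cLh^{-2}$ waveguides once $h$ is small, with $c$ independent of $L$. Take $L=1/c$. \qed

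\section{Mobility Phase Diagram}\label{diagram}
The energy of Eq.~\eqref{dnls}, normalized as in Ref.~\cite{AVA}, is $E=Pd_xh^2H$. The critical phase step $v_c=hk_c$ is therefore
\begin{equation}
v_c=\sqrt{\frac{E^{\rm HX}-E^{\rm SC}}{P\,d_x}}.
\end{equation}
While the soliton slides, its position $n_1=X/h$ obeys
\begin{equation}
\frac{dn_1}{dt}=2d_x\sqrt{v^2-v_c^2\sin^2\pi n_1}\;[1+o(1)].
\end{equation}

For $0<\beta<\beta_*$, our limit runs along the hyperbola $d_xd_y=\beta\gamma^2P^2/16$. The approximate existence border of Ref.~\cite{AVA} is a hyperbola of the same family. Equations \eqref{scal} and \eqref{barrier} give
\begin{equation}
\ln\frac1{v_c}=\big[\pi a\sqrt\beta+o(1)\big]\sqrt{d_x/d_y}.
\end{equation}
The critical anisotropy ratio for a small kick is thus asymptotic to
\begin{equation}
R_c(v)=\frac{\ln^2(1/v)}{\pi^2a(\beta)^2\beta}.
\end{equation}
To be precise, there is a constant $R_0$ such that the following holds for all small $v$. The soliton is pinned forever if $R_0\le d_x/d_y\le(1-\delta)R_c(v)$. It slides if $(1+\delta)R_c(v)\le d_x/d_y\le v^{-2/5}/\beta$. The last inequality is the condition $k\le h^4$.

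Finally, let $v$ be any fixed multiple of $v_c$ larger than $v_c$. Theorem~\ref{main}(c) shows that the corrected input crosses at least
\begin{equation}
\exp\exp\Big\{\big[\pi a\sqrt\beta+o(1)\big]\sqrt{d_x/d_y}\Big\}
\end{equation}
waveguides.

\section{Conclusions}\label{conc}
We have obtained three results for strongly anisotropic arrays. First, the mobility border observed in Ref.~\cite{AVA} is asymptotically sharp, and the critical anisotropy grows like $\ln^2(1/v)$. Second, the pendulum law holds for the full lattice equation, with radiation included. Third, a prepared slow soliton obeys this law over $\exp(ch^2/v)$ waveguides. This range exceeds $e^{C/h}$ for every $C$ throughout the interval of kicks treated, and it is doubly exponential near the threshold. The result includes the single chain, where Ref.~\cite{BF} reaches a number of sites of order $h^{-3}$.

The theorem has limits. Its constants are not explicit, so it does not certify the parameter values simulated in Ref.~\cite{AVA}. It covers slow solitons, $v\le h^5$. The longest range requires a correspondingly precise input, since the guaranteed time is inversely proportional to the input error. For the uncorrected kick we prove only $h^{-2}$ sites. A natural way to go further would be to show that the radiation created by the kick disperses. Upper bounds on the range, and the bent tracks of Ref.~\cite{AVA}, are not treated here.

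\end{document}
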